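\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Bad}{Bad}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\title[Davenport's theorem in higher dimensions]{Davenport's theorem in higher dimensions with the critical logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that almost every unimodular lattice in $\R^k$, $k\ge3$, has a set of translates of full Hausdorff dimension on which the product of the coordinates stays above a constant multiple of $(\log|z|)^{2-k}$. No rate of larger order has this property. We obtain the same result for the inhomogeneous Littlewood problem attached to almost every $p\times q$ matrix. In particular the uniform rate in Cassels' problem cannot be pushed beyond $(\log|z|)^{2-k}$ in any dimension.
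\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Remove from $\R^k$ a thin neighbourhood of the coordinate hyperplanes, bounded by $|z_1\cdots z_k|=c$. A classical question asks whether a given lattice can be translated so that it fits into what is left. Davenport~\cite{Dav} showed that in the plane this can be done for every unimodular lattice, with an absolute constant $c$. The translates that work for some $c>0$ form a set of full Hausdorff dimension~\cite{Ts}; see also~\cite{BHKV}. Cassels~\cite[p.~307]{Cas} asked what happens for $k\ge3$, and Shapira~\cite{Sh} proved that then almost every lattice has no such translate. He also proved that almost every pair $(\alpha,\beta)$ satisfies
$$
\liminf_{|n|\to\infty}|n|\,\|n\alpha-\gamma\|\,\|n\beta-\gamma'\|=0\qquad\text{for all }\gamma,\gamma'\in\R .
$$
Gorodnik and Vishe~\cite{GV} gained a power of a five-fold iterated logarithm in these statements. This leaves the problem of finding the correct rate (see~\cite[\S6.4.2]{BRV}), and with it the correct substitute for Davenport's theorem.

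For the homogeneous Littlewood problem, Badziahin and Velani~\cite{BV} conjectured that a single logarithm already produces an exceptional set of full dimension. Exceptional sets were constructed in~\cite{BM} by the method of Peres and Schlag~\cite{PS}, and in~\cite{Bad,FK} by the generalised Cantor sets of~\cite{BV}. The last two constructions miss the critical rate by a factor $\log\log$. Such a loss is natural: at each scale there are many families of thin holes, and a hole interacts with those of a growing number of earlier scales.

Here we prove the higher dimensional Davenport theorem at the critical rate, with no loss. For almost every lattice, the translates that respect the rate $(\log|z|)^{2-k}$ have full dimension, and for every rate of larger order the dimension drops. The same holds for almost every system of $p$ linear forms in $q$ variables, where $k=p+q\ge3$.

To deal with the long interaction range we group the holes of one scale into blocks. We then compare two averages, one in which all blocks are translated together and one in which they are translated independently. Their difference is squared, and the comparison is repeated on a much longer window. Distant blocks are governed by nearly independent lattices, so their frequencies can be dilated independently, and this gains a power of the window length at every step. The windows grow much faster than the degrees of the resulting trigonometric polynomials, so the process ends with a polynomial that is uniformly small.

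Section~\ref{s.main} states the results. Section~\ref{s.mixing} provides the independence of distant blocks and Section~\ref{s.holes} contains the main estimate. The theorems are deduced in Section~\ref{s.proof}, and the last section spells out three special cases.

\section{Main results}\label{s.main}

Let $k\ge3$ and let $X$ be the space of unimodular lattices in $\R^k$, with its $\mathrm{SL}_k(\R)$-invariant probability measure $\mu$. We write $|z|$ for the maximum norm, $\Nm(z)=|z_1\cdots z_k|$, and $\|x\|$ for the distance from a real number $x$ to $\Z$. Hausdorff dimension is denoted by $\dim$.

\begin{definition}
(i) For $\Lambda\in X$ and $c>0$, let $\Bad_\Lambda(c)$ be the set of $y\in\R^k$ such that
$$
\liminf_{z\in\Lambda-y,\ |z|\to\infty}(\log|z|)^{k-2}\Nm(z)\ge c .
$$
(ii) For a real $p\times q$ matrix $A$ with $p+q=k$, let $\Bad_A(c)$ be the set of $\gamma\in\R^p$ such that
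$$
\liminf_{n\in\Z^q,\ |n|\to\infty}(\log|n|)^{k-2}\prod_{j=1}^q\max(1,|n_j|)\prod_{i=1}^p\|(An-\gamma)_i\|\ge c .
$$
\end{definition}

\begin{thm}\label{t.lattice}
Let $k\ge3$. The following hold for $\mu$-almost every $\Lambda$.

\noindent{\bf (I)} For every $\varepsilon>0$ there is $c=c(k,\varepsilon)>0$ with $\dim\Bad_\Lambda(c)\ge k-\varepsilon$. In particular $\bigcup_{c>0}\Bad_\Lambda(c)$ has dimension $k$.

\noindent{\bf (II)} There are $c^*,\varepsilon^*>0$, depending only on $k$, with $\dim\Bad_\Lambda(c^*)\le k-\varepsilon^*$.
\end{thm}

\begin{thm}\label{t.matrix}
Let $p,q\ge1$ and $k=p+q\ge3$. The following hold for Lebesgue almost every $p\times q$ matrix $A$.

\noindent{\bf (I)} For every $\varepsilon>0$ there is $c=c(k,\varepsilon)>0$ with $\dim\Bad_A(c)\ge p-\varepsilon$. In particular $\bigcup_{c>0}\Bad_A(c)$ has dimension $p$.

\noindent{\bf (II)} There are $c^*,\varepsilon^*>0$, depending only on $k$, with $\dim\Bad_A(c^*)\le p-\varepsilon^*$.
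\end{thm}

\begin{remark}
If $0<h(x)=o((\log x)^{k-2})$, then every $y$ with $\liminf h(|z|)\Nm(z)>0$ lies in $\Bad_\Lambda(c^*)$. So $(\log|z|)^{k-2}$ is exactly the threshold for full dimension, and likewise in Theorem~\ref{t.matrix}. Part (II) does not hold for all lattices, as $\Z^k$ shows.
\end{remark}

\begin{remark}
Sharpness here refers to dimension. We do not prove that $\Bad_\Lambda(c)$ or $\Bad_A(c)$ is empty for large $c$.
\end{remark}

We prove the two theorems together, using a random lattice $\Lambda$.
\begin{enumerate}
\item[(L)] In the \emph{lattice case} $\Lambda$ has law $\mu$, and we put $p=k$.
\item[(M)] In the \emph{matrix case} $\Lambda=\{(l+An,n):l\in\Z^p,\ n\in\Z^q\}$, where $A$ is uniformly distributed in $[0,1]^{pq}$.
\end{enumerate}
In both cases the shift $y$ ranges over $\R^p=\R^p\times\{0\}\subset\R^k$. The symbol $\E$ denotes expectation over random lattices, $\Lambda^*$ is the dual lattice, and $e(x)=e^{2\pi ix}$. Unless stated otherwise, the constants $C$ and the constants implied by $\ll$ and $\asymp$ depend only on $k$ and on fixed auxiliary functions.

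\section{Mixing of growing order}\label{s.mixing}

Give $X$ the distance induced by the right invariant Riemannian metric on $\mathrm{SL}_k(\R)$ that comes from the Hilbert--Schmidt norm. For $S\ge1$ let $\cL(S)$ be the set of $S$-Lipschitz functions $X\to[-1,1]$. For $u\in\R^k$ with coordinate sum zero put $a(u)=\diag(2^{u_1},\dots,2^{u_k})$. The \emph{depth} of $u$ is $\min(u_1,\dots,u_p,-u_{p+1},\dots,-u_k)$ in case (M), and $\infty$ in case (L).

We use two known facts. There is $\delta_0\in(0,\frac12]$ such that for $\varphi,\varphi'\in\cL(S)$, $g\in\mathrm{SL}_k(\R)$ and $u$ of depth at least $\Delta>0$,
\begin{align}
\Big|\int\varphi(gx)\varphi'(x)\,d\mu(x)-\mu(\varphi)\mu(\varphi')\Big|&\ll S\,\|g\|_{\rm op}^{-\delta_0},\label{e.mix}\\
\big|\E\,\varphi(a(u)\Lambda)-\mu(\varphi)\big|&\ll S\,2^{-\delta_0\Delta}.\label{e.equi}
\end{align}
For smooth compactly supported functions, with Sobolev or $C^\ell$ norms in place of $S$, these are Theorems~2.1 and~1.3 of~\cite{KM}. For the dependence on $\varphi$ in~\eqref{e.equi} see also~\cite[Theorem~6.1]{BFG}. The stated forms follow by truncating and mollifying. In case (L) the left side of~\eqref{e.equi} is zero.

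The next lemma uses the inductive scheme of Bj\"orklund, Einsiedler and Gorodnik~\cite{BEG}; see also~\cite{BG}. We give the proof because we need the dependence on the order.

\begin{lemma}\label{l.multiple}
There is $C_0$ with the following property. Let $r\ge1$, $S\ge\max(r,C_0)$ and $\varphi_1,\dots,\varphi_r\in\cL(S)$. If the depths and the mutual distances of $u^1,\dots,u^r$ are at least $\Delta=(C_0r)^r\log S$, then
$$
\Big|\E\prod_{l=1}^r\varphi_l(a(u^l)\Lambda)-\prod_{l=1}^r\mu(\varphi_l)\Big|\le S^{-1}.
$$
\end{lemma}

\begin{proof}
The case $r=1$ is~\eqref{e.equi}, so let $r\ge2$. The law of $\Lambda$ is invariant under the elementary matrices $U(x)=I+xE_{ij}$, for all $i\ne j$ in case (L) and for $i\le p<j$ in case (M). Since $u^1-u^2$ has coordinate sum zero, we can choose such a pair $(i,j)$ so that the numbers $\alpha_l=u^l_i-u^l_j$ satisfy $|\alpha_1-\alpha_2|\ge\Delta/2$.

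Put $\alpha=\max_l\alpha_l$, $C'=6/\delta_0$ and $h=C'\log_2S$. There is $n\in\{1,\dots,r\}$ such that no $\alpha-\alpha_l$ lies in $((2n-1)h,(2n+1)h)$. Let $Z_l=2^{2nh+\alpha_l-\alpha}$ and $\mathcal I=\{l:Z_l\ge1\}$. Then $2^h\le Z_l\le2^{2rh}$ for $l\in\mathcal I$, and $Z_l\le2^{-h}$ otherwise. For large $C_0$, both $\mathcal I$ and its complement are non-empty.

Replace $\Lambda$ by $U(2^{2nh-\alpha}x)\Lambda$ and average over $x\in[0,1]$. This gives
$$
\E\prod_l\varphi_l(a(u^l)\Lambda)=\E\Big[\Psi\prod_{l\notin\mathcal I}\varphi_l(a(u^l)\Lambda)\Big]+O(rS2^{-h}),
$$
where
$$
\Psi=\int_0^1\prod_{l\in\mathcal I}\varphi_l\big(U(Z_lx)a(u^l)\Lambda\big)\,dx .
$$
The functions $\varphi_l(U(Z_lx)\,\cdot)$, and the products of two of them, lie in $\cL(S')$ with $S'=S^{5C'r}$. If $C_0\ge5C'$, the induction hypothesis applies with $S'$ to any collection of fewer than $r$ of the points. Hence $\E\Psi=\prod_{\mathcal I}\mu(\varphi_l)+O(1/S')$. Using also~\eqref{e.mix} with $g=U(Z_l(x-x'))$ we get
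$$
\E\Psi^2=\prod_{l\in\mathcal I}\mu(\varphi_l)^2+O(1/S'+rS2^{-\delta_0h}).
$$
So $\Psi$ is within $O(S^{-2})$ of $\prod_{\mathcal I}\mu(\varphi_l)$ in $L^2$. We finish by applying the induction hypothesis, with $S'$, to the complement of $\mathcal I$. The total error is $O(S^{-2})$, which is at most $S^{-1}$ for large $C_0$.
\end{proof}

\begin{lemma}\label{l.coupling}
There is $C_1$ with the following property. Let $r\ge2$, $0<\eta\le1/(C_1r)$ and $\Delta=(C_1r)^{2r^3}\log(1/\eta)$. Let $u^1,\dots,u^r$ have depth at least $\Delta$. Assign to each index $l$ a class $b(l)$, so that $|u^l-u^{l'}|\ge\Delta$ whenever $b(l)\ne b(l')$.

Then $\Lambda$ can be coupled with a family of independent $\mu$-distributed lattices $\Lambda_b$ so that, with probability at least $1-2\eta$,
$$
\dist\big(a(u^l)\Lambda,\,a(u^l)\Lambda_{b(l)}\big)\le\eta\qquad\text{for all }l.
$$
\end{lemma}

\begin{proof}
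The lattices without non-zero vectors shorter than $\eta$ have measure $1-O(\eta^k)$ and can be covered by $\eta^{-C}$ balls of radius $\eta/4$. So there is a partition of unity $\chi_0,\chi_1,\dots$ with at most $\eta^{-C}$ members, all in $\cL(\eta^{-C})$, such that $\mu(\chi_0)\le\eta^2$ and the other members have supports of diameter at most $\eta$.

Put $S=\eta^{-Cr-1}$ and $B=4(C_0r)^r$. For some $\rho=B^j\log S$ with $0\le j<r^2$, no distance $|u^l-u^{l'}|$ lies in $(\rho,B\rho]$. The points then fall into clusters of diameter at most $\rho$ whose mutual distances exceed $B\rho$. If $C_1$ is large then $B\rho<\Delta$, so every cluster lies in one class.

Fix labels $\nu_1,\dots,\nu_r$. For a cluster containing the point $u$, the function $x\mapsto\prod\chi_{\nu_l}(a(u^l-u)x)$, with the product over the cluster, belongs to $\cL(e^{4\rho})$. Apply Lemma~\ref{l.multiple} to these functions, once for $\Lambda$ and once, in case (L), for each $\Lambda_b$. We get
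$$
\Big|\E\prod_l\chi_{\nu_l}(a(u^l)\Lambda)-\E\prod_l\chi_{\nu_l}(a(u^l)\Lambda_{b(l)})\Big|\le(r+1)e^{-4\rho}\le S^{-1}.
$$
In each of the two models, give the $l$th point $x$ the label $\nu$ with probability $\chi_\nu(x)$, independently over $l$ given the lattices. The two label vectors have laws at total variation distance at most $\eta^{-Cr}/S=\eta$. Couple them optimally, and then sample the lattices given the labels. With probability at least $1-\eta-r\eta^2$ the labels agree and none of them is $0$.
\end{proof}

\section{The holes of a single scale}\label{s.holes}

Fix an integer $s_0$, which may be negative, and put $\lambda=2^{-s_0}$ and $\lambda_+=\max(1,\lambda)$. For a large integer $M$ let
$$
s_M=s_0+\lfloor(k-2)\log_2M\rfloor,\qquad w=2^{-s_M}.
$$
For $1\le d\le p$ let $\cT=\cT_{M,d}$ be the set of $t\in\Z^k$ with
$$
t_d=M,\qquad t_i\le M\ \text{ for all }i,\qquad t_1+\dots+t_k=s_M .
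$$
In case (M) we also require $t_i\ge0$ for $i\le p$ and $t_i\le0$ for $i>p$. We call the elements of $\cT$ \emph{sites}. They satisfy $|t|\le kM$, and $\#\cT\asymp M^{k-2}$, so that $w\,\#\cT\asymp\lambda$. With $D_t=\diag(2^{t_1},\dots,2^{t_k})$, the \emph{hole} of the site $t$ is
$$
O_t=\{y\in\R^p:\ |D_t(y-v)|\le1\text{ for some }v\in\Lambda\}.
$$
The matrix $D_t$ is a scalar multiple of $a(u)$, where $u_i=t_i-s_M/k$. This is how Lemma~\ref{l.coupling} will be applied to sites.

A site is \emph{interior} if $|t_i|\ge M^{1/2}$ for all $i$. It is \emph{regular} if it is interior and $D_t\Lambda$ has no non-zero vector of norm at most $M^{1/6}$. Put $R=\lceil\exp\sqrt{\log M}\,\rceil$. A \emph{block} is the intersection of $\cT$ with a cube $R\nu+[0,R)^k$, $\nu\in\Z^k$. Sorting the blocks by $\nu$ modulo $2$ gives $2^k$ \emph{groups}. Distinct blocks of one group are at distance at least $R$.

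For $\xi\in\Lambda^*$ we call $\omega(\xi)=2^{-M}\xi_d$ the \emph{frequency} of $\xi$. It is the $d$th coordinate of $D_t^{-1}\xi$ for every site $t$. Finally put $W=2^{\lfloor C_2\log_2M\rfloor}$, with $C_2$ from the next lemma. Throughout, ``large $M$'' may depend on $s_0$ and on $\Lambda$.

\begin{lemma}\label{l.generic}
If $C_2=C_2(k)\ge6k$ is large enough, then almost surely the following hold for all large $M$.
\begin{enumerate}
\item If $t\in\cT$, $\xi\in\Lambda^*\setminus\{0\}$ and $|D_t^{-1}\xi|\le\frac12$, then $|\omega(\xi)|\ge1/W$.
\item If $t,t'$ are interior, $\xi,\xi'\in\Lambda^*$, $|D_t^{-1}\xi|\le4$, $|D_{t'}^{-1}\xi'|\le4$ and $\xi+\xi'\ne0$, then $|\omega(\xi+\xi')|\ge1/W$.
\item At most $2M^{k-2-1/4}$ sites are not regular.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof implied constants may depend on $s_0$. For a box $\mathcal R=\prod_i[-r_i,r_i]$ we have
\begin{equation}\label{e.first}
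\E\,\#(\mathcal R\cap\Lambda^*\setminus\{0\})\ll\vol\mathcal R,
\end{equation}
provided that in case (M) $r_i\ge\frac12$ for $i\le p$ and $r_i\le\frac12$ for $i>p$. In case (L) this follows from Siegel's formula $\int\sum_{v\in\Lambda\setminus\{0\}}f(v)\,d\mu=\int_{\R^k}f$ (see~\cite{Si}), since duality preserves $\mu$. In case (M) the dual vectors are $(h,h'-A^{\top}h)$ with $h,h'$ integral. Those in $\mathcal R\setminus\{0\}$ have $h\ne0$, and then $A^\top h$ is uniformly distributed modulo $\Z^q$.

By~\eqref{e.first}, statement (1) fails with probability $\ll\#\cT/(wW)$, which is summable in $M$.

For (2) let $\eta=M^{-5k}$, and let $\Delta\asymp\log M$ be given by Lemma~\ref{l.coupling} with $r=2$. Suppose first that $|t-t'|<\Delta$. If (2) fails, then $\xi+\xi'$ is a non-zero dual vector in a box of volume $\ll2^{k\Delta}/(wW)$. By~\eqref{e.first} the total probability of this is summable when $C_2$ is large. This also covers the case where $\xi$ or $\xi'$ is zero, by taking $t=t'$.

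Now let $|t-t'|\ge\Delta$ and $\xi,\xi'\ne0$. Outside an event of probability $2\eta$, Lemma~\ref{l.coupling} turns a failure of (2) into a pair of non-zero vectors of norm at most $5$, in two independent random lattices of covolume $w$, whose $d$th coordinates have sum $O(\eta)$. By Siegel's formula this has probability $\ll\eta w^{-2}$. The sum over all $t,t'$ is again summable in $M$.

For (3), the number of non-interior sites is $O(M^{k-2-1/2})$. Under $\mu$, the lattice $D_t\Lambda$ has a non-zero vector of norm at most $2M^{1/6}$ with probability $\ll wM^{k/6}\ll M^{-1/2}$. By Lemma~\ref{l.coupling}, eight interior sites at mutual distance at least $R$ are therefore all irregular with probability $\ll M^{-4}$. If more than $M^{k-2-1/4}$ interior sites are irregular, then they form $\gg M^{8(k-2)-2}$ such octuples, because $R=M^{o(1)}$. By Markov's inequality this has probability $\ll M^{-2}$. The Borel--Cantelli lemma completes the proof.
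\end{proof}

Let $K(x)=(\sin\pi x/\pi x)^2$ be the Fej\'er kernel, so that $\widehat K(\omega)=\max(0,1-|\omega|)$. For a function $f$ on $\R$ write
$$
\cE_Lf=\int f(Lx)K(x)\,dx .
$$
Fix a Schwartz function $\psi\ge0$ on $\R^k$ such that $\widehat\psi\ge0$ is supported in $[-4,4]^k$ and $\widehat\psi\ge1$ on $[-2,2]^k$. For instance, $\widehat\psi$ can be the convolution square of an even bump function. Put $h_t(z)=\sum_{v\in\Lambda}\psi(z-D_tv)$ and $g_t(x)=h_t(x\mathbf e_d)$, where $\mathbf e_d$ is the $d$th basis vector. By Poisson summation,
\begin{equation}\label{e.g}
g_t(x)=w\sum_{\xi\in\Lambda^*}\widehat\psi(D_t^{-1}\xi)\,e(\omega(\xi)x).
\end{equation}
This function and its Fourier coefficients are both non-negative, which will let us use the majorant principle of Hardy and Littlewood. If $D_t\Lambda$ has no non-zero vector of norm at most $1$, then $h_t\ll1$. For a block $b$, let $G_b$ be the sum of $g_t$ over the regular sites of $b$, and let $|b|$ be the number of these sites.

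\begin{lemma}\label{l.block}
Assume that $M$ is large and that (2) of Lemma~\ref{l.generic} holds. Let $W'\ge W$ and $L\ge1$, and let $a,a'\ge0$ be integers with $1\le n=a+a'\le\frac12(\log M)^{1/10}$. Put
$$
\Phi_b(z)=\cE_{W'}\big[G_b(\cdot+z)^a\,G_b^{a'}\big].
$$
Then $\Phi_b(z)\le(Cn)^{Cn}w|b|$ for all $z$. If $a,a'\ge1$, then moreover
$$
\cE_L\Phi_b\le(Cn)^{Cn}\big(L^{-1/4}+M^{-1/14}\big)w|b| .
$$
\end{lemma}

\begin{proof}
For regular $t,t'$ let $I_{t,t'}(z,z')=\cE_{W'}[g_t(\cdot+z)g_{t'}(\cdot+z')]$. When we expand by~\eqref{e.g}, only the terms with $\xi+\xi'=0$ survive, by (2). So $I_{t,t'}$ is the integral of $h_t(D_ty+z\mathbf e_d)h_{t'}(D_{t'}y+z'\mathbf e_d)$ over $y\in\R^k/\Lambda$. Unfolding gives
$$
I_{t,t'}(z,z')=w\int_{\R^k}\psi(x)\,h_{t'}\big(D_{t'-t}x+(z'-z)\mathbf e_d\big)\,dx .
$$
By regularity and the decay of $\psi$, the integral of $h_{t'}$ over a segment of length $M^{1/6}$ is $O(1)$. Its average over a segment of length $Z$ is therefore $\ll Z^{-1}+M^{-1/6}$. Some coordinate of $t'-t$ is at least $|t-t'|/k$. We integrate first in that coordinate, or first in $z$, and use $\psi(x)\ll\prod_i(1+x_i^2)^{-1}$ and $K(x)\ll(1+x^2)^{-1}$. This gives
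\begin{equation}\label{e.pair}
I_{t,t'}(z,z')\ll w\big(2^{-|t-t'|/k}+M^{-1/6}\big),\qquad
\cE_LI_{t,t'}(\cdot,0)\ll w\big(L^{-1}+M^{-1/6}\big).
\end{equation}

Let $2\le n\le(\log M)^{1/10}$. In each term of the expansion of $G_b^n$, keep two factors whose sites are farthest apart and bound the others by $O(1)$. Then
$$
G_b^n\le C^n\sum_{t,t'}(2|t-t'|+1)^{kn}g_tg_{t'} .
$$
Since $(2R)^{k(n+1)}M^{-1/6}\le1$, the first bound in~\eqref{e.pair} yields
$$
\cE_{W'}G_b(\cdot+z)^n\le(Cn)^{Cn}w|b|\qquad\text{for all }z.
$$
For $n=1$ this holds because $\cE_{W'}g_t(\cdot+z)=w\widehat\psi(0)$. H\"older's inequality gives the first assertion, in fact for all $n\le(\log M)^{1/10}$.

If $a=a'=1$, take the geometric mean of the first terms of the two bounds in~\eqref{e.pair}. This shows that $\cE_L\Phi_b\ll(L^{-1/2}+M^{-1/7})w|b|$. The general case follows by the Cauchy--Schwarz inequality from this case and the first assertion for the exponents $2a-1$ and $2a'-1$.
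\end{proof}

Fix a group of blocks. A \emph{mode} is a pair $(t,\xi)$, where $t$ is a regular site of the group, $\xi\in\Lambda^*$ and $|D_t^{-1}\xi|\le\frac12$. Given a $2m$-tuple of modes and a block $b$, let $\omega_b$ be the sum of the frequencies of those among the first $m$ modes whose sites lie in $b$. Define $\omega'_b$ in the same way from the last $m$ modes. Put
$$
Q=2^{30},\qquad \kappa=\frac1{280\,C_2},\qquad\delta=\frac{\kappa}{Q+3}.
$$
For a positive integer $J$ and $\ell\ge1$ let
$$
j_\ell=JQ^{\ell-1},\qquad L_\ell=2^{j_\ell},\qquad W_\ell=W\sqrt{L_\ell}.
$$
Let $\ell_*$ be the first $\ell$ with $j_\ell\ge(\log M)^2$. For large $M$ and $\ell\le\ell_*$ we have
\begin{equation}\label{e.range}
j_\ell\le Q(\log M)^2,\qquad 2^\ell\le4(\log M)^{1/15}.
\end{equation}
With $m=2^\ell$, define the following sum over all $2m$-tuples of modes:
$$
V_\ell=\Big(\frac w{\lambda_+}\Big)^{2m}\sum\widehat K\Big(L_\ell\sum_b\omega_b\Big)\Big(1-\prod_b\widehat K(W_\ell\,\omega_b)\Big)\prod_b\widehat K\big(W_{\ell+1}(\omega_b+\omega'_b)\big).
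$$
All its terms are non-negative, and it does not depend on the shift $y$.

\begin{lemma}\label{l.V}
Let $J$ be large in terms of $k$. Almost surely, for all large $M$, we have $V_\ell\le L_\ell^{-\kappa}$ for every group and all $1\le\ell\le\ell_*$.
\end{lemma}

\begin{proof}
Write $L=L_\ell$. For any fixed $C$, a large $J$ makes $(Cm)^{Cm}\le\frac14L^\kappa$ for all $\ell\ge1$. The middle factor in $V_\ell$ is at most $\min(1,W_\ell\sum_b|\omega_b|)$.

Assign a block to each of the $2m$ positions. Suppose that $b$ receives $a_b$ positions from the first half and $a'_b$ from the second. We have $\widehat\psi(D_t^{-1}\xi)\ge1$ for every mode. So by~\eqref{e.g} the tuples with this assignment satisfy
\begin{multline}\label{e.physical}
w^{2m}\sum\widehat K\Big(L\sum_b\omega_b\Big)\prod_b\widehat K\big(W_{\ell+1}(\omega_b+\omega'_b)\big)\\
\le\int\prod_b\cE_{W_{\ell+1}}\big[G_b(\cdot+Lx)^{a_b}G_b^{a'_b}\big]\,K(x)\,dx .
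\end{multline}
There are at most $(2m)^{2m}$ partitions of the positions, and $\sum_bw|b|\ll\lambda$. By Lemma~\ref{l.block}, the sum of~\eqref{e.physical} over all assignments is at most $(Cm)^{Cm}\lambda_+^{2m}$. We now consider two cases.

\vspace{2mm}
\noindent{\bf (a)} $L\le W^{10}$. Suppose that no block occurs in both halves. Then every non-zero term has $|\omega_b|\le1/W_{\ell+1}$ for all $b$, so its middle factor is at most $mW_\ell/W_{\ell+1}\le m/L$. If some block occurs in both halves, apply the second assertion of Lemma~\ref{l.block} to that block in~\eqref{e.physical}, and the first assertion to the others. Altogether
$$
V_\ell\le(Cm)^{Cm}\big(L^{-1/4}+M^{-1/14}\big).
$$
Since $L\le M^{10C_2}$, we have $M^{-1/14}\le L^{-2\kappa}$, and the claim follows.

\vspace{2mm}
\noindent{\bf (b)} $L>W^{10}$. If $|\omega_b|\le L^{-3/4}$ for all $b$, then the middle factor is at most $mWL^{-1/4}\le mL^{-3/20}$. Hence $V_\ell\le(Cm)^{Cm}L^{-3/20}+Y$, where $Y$ is $w^{2m}$ times the number of $2m$-tuples of modes with
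\begin{equation}\label{e.res}
\Big|\sum_b\omega_b\Big|\le\frac1L,\qquad\max_b|\omega_b|\ge L^{-3/4},\qquad\max_b|\omega_b+\omega'_b|\le\frac1W .
\end{equation}
We show that
\begin{equation}\label{e.EY}
\E Y\le M^{o(1)}L^{-1/4}.
\end{equation}
Then $Y>L^{-1/8}$ has probability at most $M^{o(1)}W^{-1}$. This is summable over $\ell\le\ell_*$ and $M$, and the lemma follows.

Fix interior sites $t^1,\dots,t^{2m}$ of the group, occupying $\sigma$ distinct blocks, and let $Y_{\mathbf t}$ be their contribution to $Y$. A regular site carries at most $g_t(0)/w\ll1/w$ modes, so $Y_{\mathbf t}\le C^m$. Apply Lemma~\ref{l.coupling} with $r=2m$, $\eta=\exp(-(\log M)^3)$ and the blocks as classes. Its hypotheses hold, because~\eqref{e.range} gives $\Delta\le R$. The event on which the coupling fails contributes at most $2C^m\eta$ to $\E Y_{\mathbf t}$.

On the complementary event, $D_{t^l}^{-1}\Lambda^*_{b(l)}$ is the image of $D_{t^l}^{-1}\Lambda^*$ under a matrix $I+O(\eta)$. Since $m\eta=o(1/L)$, the tuples counted by $Y_{\mathbf t}$ inject into tuples of vectors $\zeta_l\in D_{t^l}^{-1}\Lambda^*_{b(l)}$ with $|\zeta_l|\le1$. Their $d$th coordinates satisfy~\eqref{e.res} with every inequality weakened by a factor $2$.

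Now we dilate the blocks independently. Fix $d'\ne d$, and let $H_\tau$ be the diagonal matrix with entries $\tau$ at $d$, $1/\tau$ at $d'$ and $1$ elsewhere. It commutes with all $D_t$ and preserves $\mu$. So we may write $\Lambda_b^*=H_{\tau_b}\widetilde\Lambda_b^*$, where the $\widetilde\Lambda_b$ have law $\mu$, the $\tau_b$ are uniform in $[1,2]$, and all of these are independent. The vectors $\widetilde\zeta_l=H_{\tau_{b(l)}}^{-1}\zeta_l$ have norm at most $2$, and their block sums satisfy
$$
\Big|\sum_b\tau_b\,\widetilde\omega_b\Big|\le\frac2L,\qquad\max_b|\widetilde\omega_b|\ge\frac14L^{-3/4},\qquad\max_b|\widetilde\omega_b+\widetilde\omega'_b|\le\frac2W .
$$
If $Y_{\mathbf t}\ne0$, then regularity also implies that no $D_{t^l}\widetilde\Lambda_{b(l)}$ has a non-zero vector of norm at most $1$.

Fix the lattices $\widetilde\Lambda_b$ and a tuple satisfying the second inequality. The first inequality then holds with probability at most $16L^{-1/4}$ over the $\tau_b$. After this we drop the second inequality, and the remaining count factorises over the blocks.

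Consider a block with set of positions $\mathcal I$, and let $\widetilde g_t$ be defined as $g_t$ but from $\widetilde\Lambda_b$. By~\eqref{e.g}, the count for this block, multiplied by $w^{|\mathcal I|}$, is at most
$$
2\,\cE_{W/4}\prod_{l\in\mathcal I}\widetilde g_{t^l}\le C^{|\mathcal I|}\,\cE_{W/4}\,\widetilde g_t,
$$
where $t$ is any one of the $t^l$, $l\in\mathcal I$. Siegel's formula applied to~\eqref{e.g} gives $\E\,\cE_{W/4}\,\widetilde g_t\ll w+1/W\ll w$. Therefore
$$
\E Y_{\mathbf t}\le C^m\big(L^{-1/4}w^{\sigma}+\eta\big).
$$
Finally, by~\eqref{e.range}, we have $\sum_{\mathbf t}w^\sigma\le(Cm\lambda_+R^k)^{2m}=M^{o(1)}$ and $(\#\cT)^{2m}\eta\le1/L$. This proves~\eqref{e.EY}.
\end{proof}

A \emph{cube of level $M$} is a closed dyadic cube of side $2^{-M}$ in $\R^p$.

\begin{definition}
A set $E\subset\R^p$ is \emph{$(B,J)$-thin at level $M$} if it is covered by measurable sets $E_j$, $J\le j\le M$, such that
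$$
\vol(E_j\cap\mathcal C)\le B\,2^{-\delta j}\vol\mathcal C\qquad\text{for every cube $\mathcal C$ of level $M-j$.}
$$
\end{definition}

We will use the following observation. Let $f\ge0$, and suppose that
\begin{equation}\label{e.window}
\int f(y+2^{j-M}x\mathbf e_d)K(x)\,dx\le\theta\qquad\text{and}\qquad f(y)\ge1
\end{equation}
for all $y$ in a measurable set $E$. Then $E$ has density at most $5\theta$ in every cube of level $M-j$. Indeed $K\ge4/\pi^2$ on $[-\frac12,\frac12]$, so this density bound holds on every segment of length $2^{j-M-1}$ parallel to $\mathbf e_d$.

Let $\phi$ be a real Schwartz function on $\R^k$ with $\widehat\phi$ supported in $[-\frac12,\frac12]^k$. Put
$$
f_t(y)=\sum_{v\in\Lambda}\phi(D_t(y-v))=w\sum_{\xi\in\Lambda^*}\widehat\phi(D_t^{-1}\xi)\,e(\xi\cdot y).
$$
Let $F$ be the sum of $f_t$ over all regular sites, and let $\overline F$ be $w\widehat\phi(0)$ times their number. The following is our main estimate. It applies both when $\lambda$ is small and when $\lambda$ is large.

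\begin{proposition}\label{p.main}
Let $\phi$ be as above, let $\vartheta>0$, and let $J$ be large in terms of $k,\phi,\vartheta$. If $|s_0|$ is large in terms of $k,\phi,\vartheta,J$, then almost surely, for all large $M$ and all $d\le p$, the set
$$
\{y\in\R^p:\ |F(y)-\overline F|\ge\vartheta\lambda_+\}
$$
is $(10\cdot2^k,J)$-thin at level $M$.
\end{proposition}

\begin{proof}
Let $F_b$ be the sum of $f_t-w\widehat\phi(0)$ over the regular sites of the block $b$, and let $\Theta=2^{-k}\vartheta\lambda_+$. It suffices to fix a group and to show that $\{|\sum_bF_b|\ge\Theta\}$ is $(10,J)$-thin, where $b$ runs over the group. We assume the conclusions of Lemmas~\ref{l.generic} and~\ref{l.V}.

Give every block its own translation variable $x_b\in\R$, write $\mathbf x=(x_b)$, and put
$$
P_0(y,\mathbf x)=\Theta^{-2}\Big(\sum_bF_b(y+2^{-M}x_b\mathbf e_d)\Big)^2 .
$$
We use two averaging operators. The operator $\Sigma_L$ adds the same amount $Lx$ to all the $x_b$, where $x$ has density $K$. The operator $\Pi_L$ adds independent amounts with this law. They multiply the character $e(\sum_b\omega_bx_b)$ by $\widehat K(L\sum_b\omega_b)$ and by $\prod_b\widehat K(L\omega_b)$ respectively. With $\theta_\ell=L_\ell^{-\delta}$ define
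$$
P_\ell=\theta_\ell^{-2}\big(\Sigma_{L_\ell}(1-\Pi_{W_\ell})P_{\ell-1}\big)^2\ge0,\qquad1\le\ell\le\ell_* .
$$

By induction, $P_\ell$ is a sum over $2m$-tuples of modes $(t^l,\xi_l)$, where $m=2^\ell$, of multiples of
$$
e\Big(\sum_l\xi_l\cdot y\Big)\,e\Big(\sum_b(\omega_b+\omega'_b)x_b\Big).
$$
All multipliers lie in $[0,1]$. So the coefficients are bounded by $T_\ell(w/\lambda_+)^{2m}$, where $T_0$ depends only on $k,\phi,\vartheta$ and $T_\ell=\theta_\ell^{-2}T_{\ell-1}^2$. If $J$ is large, then $T_\ell\le L_\ell^{3\delta}$ for all $\ell\ge1$. The expansion also shows that adding $x$ to all the $x_b$ has the same effect as adding $2^{-M}x\mathbf e_d$ to $y$.

We claim that for all $y$ and $\mathbf x$,
\begin{equation}\label{e.claim}
\Pi_{W_\ell}P_{\ell-1}\le\theta_\ell\quad(1\le\ell\le\ell_*),\qquad P_{\ell_*}<1 .
\end{equation}
Under $\Pi_{W_1}$ the functions $F_b$ are independent, and they have mean zero by (1) of Lemma~\ref{l.generic}. Their Fourier coefficients are dominated by a constant times those of $G_b$. So Lemma~\ref{l.block} gives
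$$
\Pi_{W_1}P_0\ll\Theta^{-2}\sum_b\cE_{W_1}G_b^2\ll\vartheta^{-2}\lambda/\lambda_+^2=\vartheta^{-2}2^{-|s_0|}.
$$
This is at most $\theta_1$ when $|s_0|$ is large.

For $\ell\ge1$, expand $\Pi_{W_{\ell+1}}P_\ell$ and take absolute values. Keep the multiplier of $\Sigma_{L_\ell}(1-\Pi_{W_\ell})$ in the first factor of the square, and bound it by $1$ in the second. By Lemma~\ref{l.V},
$$
\Pi_{W_{\ell+1}}P_\ell\le T_\ell V_\ell\le L_\ell^{3\delta-\kappa}=L_\ell^{-Q\delta}=\theta_{\ell+1}.
$$

It remains to bound $P_{\ell_*}$. Every $m$-tuple of modes extends to a $2m$-tuple with $\omega'_b=-\omega_b$, by repeating its sites with the opposite vectors. So the sum of the multiplier of $\Sigma_{L_\ell}(1-\Pi_{W_\ell})$ over all $m$-tuples is at most $(\lambda_+/w)^{2m}V_\ell$. Hence
$$
P_\ell\le T_\ell\,(\lambda_+/w)^{2m}V_\ell^2\le M^{2km}L_\ell^{-\kappa}.
$$
For $\ell=\ell_*$ this is less than $1$, by~\eqref{e.range} and because $j_{\ell_*}\ge(\log M)^2$. This proves~\eqref{e.claim}.

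Now put $\mathbf x=0$. By~\eqref{e.claim}, the set $\{P_0\ge1\}$ is covered by the sets
$$
E_{j_\ell}=\{y:\ P_{\ell-1}(y,0)\ge1>P_\ell(y,0)\},\qquad1\le\ell\le\ell_* .
$$
At a point of $E_{j_\ell}$ we have
$$
\Sigma_{L_\ell}P_{\ell-1}\le\theta_\ell\sqrt{P_\ell}+\Sigma_{L_\ell}\Pi_{W_\ell}P_{\ell-1}\le2\theta_\ell .
$$
So~\eqref{e.window} holds with $f=P_{\ell-1}(\cdot,0)$, $j=j_\ell$ and $\theta=2\cdot2^{-\delta j_\ell}$. This gives the required density bound.
\end{proof}

\section{Proof of Theorems~\ref{t.lattice} and~\ref{t.matrix}}\label{s.proof}

We need two more lemmas. The first relates the holes to the sets $\Bad_\Lambda(c)$ and $\Bad_A(c)$, both of which we now denote by $\Bad(c)$.

\begin{lemma}\label{l.dictionary}
If $y\notin O_t$ for all $t\in\cT_{M,d}$, all $d\le p$ and all large $M$, then $y\in\Bad(c)$ for some $c=c(k,s_0)>0$.
\end{lemma}

\begin{proof}
In case (L) let $z\in\Lambda-y$ and $z_i^+=|z_i|$. In case (M) let $z=(l+An-y,n)$, with $l$ chosen so that the first $p$ coordinates lie in $[-\frac12,\frac12]$. Then put $z_i^+=|z_i|$ for $i\le p$ and $z_i^+=\max(1,|z_i|)$ for $i>p$. Let $\beta_i=\lfloor-\log_2z_i^+\rfloor\in\Z\cup\{\infty\}$, and assume that $H=-\min_i\beta_i=\lceil\log_2|z|\rceil$ is large. It suffices to show that $\sum_i\beta_i<s_{2kH}$, since then $\prod_iz_i^+\gg\lambda H^{2-k}$.

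Suppose not, and put $\Gamma(M)=\sum_i\min(\beta_i,M)-s_M$. Then $\Gamma(\lfloor H/k\rfloor)<0$. Also $\Gamma(2kH)\ge0$. Indeed this is our assumption if all $\beta_i\le2kH$, and otherwise the sum in $\Gamma(2kH)$ is at least $2kH-(k-1)H$.

Let $M>\lfloor H/k\rfloor$ be minimal with $\Gamma(M)\ge0$, and let $\nu=\#\{i:\beta_i\ge M\}$. Then $0\le\Gamma(M)\le\Gamma(M-1)+\nu<\nu$. In the vector $(\min(\beta_i,M))_i$, subtract $1$ from $\Gamma(M)$ of the entries equal to $M$. The result is a site $t\in\cT_{M,d}$ for some $d\le p$, and $t_i\le\beta_i$ for all $i$. So $|D_tz|\le1$ and $y\in O_t$, a contradiction.
\end{proof}

The second lemma is a version of the Cantor set constructions in~\cite{PS} and~\cite{BV}.

\begin{lemma}\label{l.cantor}
Let $B,\varepsilon>0$, and let $J$ be large in terms of $k,B,\varepsilon$. For $M\ge M_0$ let $\mathcal H_M$ be a family of cubes of level $M$ whose union is $(B,J)$-thin at level $M$.
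\begin{enumerate}
\item There is a set of dimension at least $p-\varepsilon$ each of whose points lies, for every $M\ge M_0$, in a cube of level $M$ that is not in $\mathcal H_M$.
\item If $Y\subset[0,1]^p$ and, for every $M\ge M_0$, all cubes of level $M$ that meet $Y$ are in $\mathcal H_M$, then $\dim Y\le p-\delta/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $\varrho>0$ with $1-\varrho\ge\max(2^{-\varepsilon},2^{-\delta/2})$, and then $J$ with $B\sum_{j\ge J}2^{-\delta j/2}\le\varrho/2$. Suppose that the set of points with the stated property has dimension less than $p-\varepsilon$. Cover it by sets $U_i$ of diameter at most $2^{-M_i}$, where the $M_i$ are positive integers and $3^p\sum_i2^{-(p-\varepsilon)M_i}\le\varrho/2$.

Start with $\cK_0=[0,1]^p$. Obtain $\cK_M$ by dividing $\cK_{M-1}$ into cubes of level $M$ and discarding those that are in $\mathcal H_M$ or meet some $U_i$ with $M_i=M$. We show by induction that $\vol\cK_M\ge(1-\varrho)\vol\cK_{M-1}$. Since $\cK_{M-1}\subset\cK_{M-j}$, the discarded volume is at most
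$$
\sum_{j=J}^MB2^{-\delta j}\vol\cK_{M-j}+\frac\varrho2\,2^{-\varepsilon M}
\le\Big(B\sum_{j\ge J}2^{-\delta j}(1-\varrho)^{-j}+\frac\varrho2\Big)\vol\cK_{M-1},
$$
and this is at most $\varrho\vol\cK_{M-1}$. So the compact sets $\cK_M$ have a common point. It has the stated property but lies in no $U_i$, a contradiction.

(2) Let $v_M$ be the total volume of the cubes of level $M$ that meet $Y$. Thinness gives $v_M\le B\sum_{j=J}^M2^{-\delta j}v_{M-j}$ for $M\ge M_0$. By the choice of $J$ and induction, $2^{\delta M/2}v_M$ is bounded. So the upper box dimension of $Y$ is at most $p-\delta/2$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t.lattice} and~\ref{t.matrix}]
Fix a Schwartz function $\phi^+\ge0$ with $\phi^+\ge1$ on $[-2,2]^k$ and with Fourier transform supported in $[-\frac12,\frac12]^k$. A suitable multiple of a dilate of $\psi$ will do.

\vspace{2mm}
\noindent{\bf (I)} Take $\phi=\phi^+$, $\vartheta=\frac12$ and $B=k(10\cdot2^k+1)$. Choose $J$ large enough for Lemma~\ref{l.cantor} and Proposition~\ref{p.main}. Then choose $s_0>0$ so large that the proposition applies and $\overline F\le\frac12$.

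Let $\mathcal H_M$ consist of the cubes of level $M$ that meet a hole $O_t$ with $t\in\cT_{M,d}$ for some $d\le p$. Since $t_i\le M$ for all $i$, we have $f_t\ge1$ on such a cube. If $t$ is regular, the cube lies in $\{|F-\overline F|\ge\frac12\}$, which is thin by Proposition~\ref{p.main}.

Let $f$ be the sum of $f_t$ over the remaining sites of $\cT_{M,d}$. By (1) and (3) of Lemma~\ref{l.generic}, for all $y$,
$$
\int f(y+2^{-M}Wx\mathbf e_d)K(x)\,dx\le2M^{k-2-1/4}\,w\,\widehat\phi(0)\ll M^{-1/4}.
$$
We have $M^{-1/4}=o(W^{-\delta})$. So~\eqref{e.window}, with $j=\log_2W$, shows that $\{f\ge1\}$ is $(1,J)$-thin for large $M$.

Thus, almost surely, the union of $\mathcal H_M$ is $(B,J)$-thin for all large $M$. By Lemma~\ref{l.cantor}(1), a set of dimension at least $p-\varepsilon$ avoids all holes of large level. By Lemma~\ref{l.dictionary} this set is contained in $\Bad(c)$, where $c$ depends only on $k$ and $\varepsilon$. Letting $\varepsilon$ run through a sequence tending to zero proves (I).

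\vspace{2mm}
\noindent{\bf (II)} Take $\phi(z)=(r^2-\sum_iz_i^2)\phi^+(z)$, with a constant $r\ge1$ so large that $\widehat\phi(0)\ge1$. Then $\widehat\phi$ is supported in $[-\frac12,\frac12]^k$, and $\phi(z)\le0$ for $|z|\ge r$. We use only $d=1$. By Lemma~\ref{l.generic}(3) there is $\vartheta=\vartheta(k)>0$ with $\overline F\ge\vartheta\lambda$ for large $M$. Choose $J$ large enough for Lemma~\ref{l.cantor} and Proposition~\ref{p.main}, and then $s_0<0$ with $|s_0|$ large enough for the proposition. Now $\lambda_+=\lambda$.

Let $c^*$ be a large multiple of $\lambda$. Let $y\in\Bad(c^*)$ be such that $y_1\ne v_1$ for all $v\in\Lambda$. This condition removes a countable union of affine subspaces of dimension $p-1$. We claim that for large $M$ there are no $t\in\cT_{M,1}$ and $z\in\Lambda-y$ with $|D_tz|\le r+1$.

Such a $z$ would have $0<|z_1|\le(r+1)2^{-M}$, so $|z|\to\infty$ as $M\to\infty$. It would also have $\log|z|\ll M$, and the product in the definition of $\Bad(c^*)$ would be at most $(r+1)^kw\ll\lambda M^{2-k}$. This is impossible for infinitely many $M$ if $c^*/\lambda$ is large, and the claim follows.

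So for all large $M$ we have $F\le0$ on every cube of level $M$ that contains $y$. These cubes lie in the thin set $\{|F-\overline F|\ge\vartheta\lambda\}$. Lemma~\ref{l.cantor}(2) applies equally in every unit dyadic cube. By countable stability of the dimension we obtain $\dim\Bad(c^*)\le p-\delta/2$.

\vspace{2mm}
Case (L) gives Theorem~\ref{t.lattice}. Case (M) gives Theorem~\ref{t.matrix}, since $\Bad_A(c)$ depends only on $A$ modulo integer matrices.
\end{proof}

\section{Examples}

\subsection{Products of inhomogeneous linear forms}
Outside a countable union of hyperplanes, the translate $\Lambda-y$ has no point with a vanishing coordinate. So Theorem~\ref{t.lattice} can be put in the form of Davenport's theorem. For almost every unimodular lattice $\Lambda\subset\R^k$, the set of $y$ with
$$
\inf_{z\in\Lambda-y}\big(\log(2+|z|)\big)^{k-2}\,|z_1\cdots z_k|>0
$$
has dimension $k$. By~\cite{Sh} this set is empty if the logarithm is omitted.

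\subsection{Simultaneous approximation}
Take $q=1$ and $p\ge2$ in Theorem~\ref{t.matrix}. For almost every $\alpha\in\R^p$, the set of $\gamma\in\R^p$ with
$$
\liminf_{|n|\to\infty}|n|(\log|n|)^{p-1}\,\|n\alpha_1-\gamma_1\|\cdots\|n\alpha_p-\gamma_p\|>0
$$
has dimension $p$. So in a statement of the type proved in~\cite{GV}, asserting that a weighted lower limit vanishes for all shifts, the weight cannot be as large as $(\log|n|)^{p-1}$.

\subsection{One linear form}
Take $p=1$ and $q\ge2$. For almost every $\alpha\in\R^q$, the set of $\gamma\in\R$ with
$$
\liminf_{|n|\to\infty}(\log|n|)^{q-1}\,\|n_1\alpha_1+\dots+n_q\alpha_q-\gamma\|\prod_{j=1}^q\max(1,|n_j|)>0
$$
has dimension one. In all three examples the dimension ceases to be full when the power of the logarithm is replaced by any function of smaller order.

\end{document}
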